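\documentclass[reqno]{article}
\usepackage{amssymb,mathtools,amsthm,amsmath}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Rea}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\lmin}[1]{\lambda_{\min}^{(#1)}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Ferromagnetic ordering of energy levels for token graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L_k(G)$ be the Laplacian of the $k$-th token graph of a connected weighted graph $G$ on $n$ vertices, and let $\lmin{k}(G)$ be the least eigenvalue that it does not inherit from $L_{k-1}(G)$. Nachtergaele, Spitzer and Starr conjectured that $\lmin{k}(G)$ increases with $k$. The first level of this conjecture is Aldous' spectral gap conjecture for token graphs. The last level fails for the hexagon.

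We show that every graph satisfies
\[
\lmin{k}(G)\geq \Big(1-C\frac{\log k}{\log n}\Big)\frac{k}{k-1}\,\lmin{k-1}(G)
\]
for an absolute constant $C$, and deduce that the conjecture holds on every graph at all levels $k\leq c\log n/\log\log n$. For discrete tori, and more generally for abelian Cayley graphs of bounded degree, we prove it at all levels $k\leq n/2-o(n)$. The main argument is a version of Garland's method for the heat kernel.
\end{abstract}

\section{Introduction}

Let $G$ be a connected graph on the vertex set $V=[n]$, with positive weights $w_{uv}$ on its edges (we put $w_{uv}=0$ on non-edges). The \emph{$k$-th token graph} $F_k(G)$ has one vertex for each $k$-subset of $V$. Two subsets are joined, with weight $w_{uv}$, when their symmetric difference is an edge $\{u,v\}$; see \cite{AGRR,FM}. Its Laplacian $L_k(G)$ generates the symmetric exclusion process with $k$ particles. It is also the Hamiltonian of the spin-$\frac12$ Heisenberg ferromagnet on $G$, restricted to states with $k$ reversed spins.

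Dalf\'o et al.\ \cite{Dalfo} proved that, for $k\leq n/2$, the spectrum of $L_k(G)$ contains that of $L_{k-1}(G)$. As in \cite{Lew}, we call the remaining eigenvalues \emph{non-trivial}, and write $\lmin{k}(G)$ for the least of them. In physical terms, this is the least energy of a state of total spin $n/2-k$. Using Garland's method \cite{Garland}, Lew \cite{Lew} showed for unweighted graphs that
\begin{equation}\label{eq:lew}
\lmin{k}(G)\geq \frac{k}{k-1}\lmin{k-1}(G)-k .
\end{equation}
This gives no information when the eigenvalues are small, as they are on a large grid. Our main result replaces the additive error by a relative one, which does not depend on the edges or their weights.

\begin{theorem}\label{thm:step}
There is an absolute constant $C$ such that, for every connected weighted graph $G$ on $n$ vertices and every $2\leq k\leq n/2$,
\[
\lmin{k}(G)\geq \Big(1-C\frac{\log k}{\log n}\Big)\frac{k}{k-1}\,\lmin{k-1}(G).
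\]
\end{theorem}

Say that $G$ is \emph{ordered at level $k$} if
\[
\lmin{k}(G)<\lmin{j}(G)\qquad\text{for all } k<j\leq n/2 .
\]
This means that adding further tokens creates no new eigenvalue in $[0,\lmin{k}(G)]$. Theorem \ref{thm:step} leads to the following result.

\begin{theorem}\label{thm:order}
There is an absolute constant $c>0$ such that every connected weighted graph on $n$ vertices is ordered at every level $k\geq 1$ with $k\log(2k)\leq c\log n$.
\end{theorem}

For discrete tori we can reach almost all levels.

\begin{theorem}\label{thm:tori}
For every $d$ there is a constant $C_d$ with the following property. Let $G$ be a connected unweighted Cayley graph of degree $d$ on an abelian group of order $n$. Then $G$ is ordered at every level $k$ with
\[
1\leq k\leq n/2-C_d\,n^{1-1/(4d+4)} .
\]
\end{theorem}

The factor $k/(k-1)$ in Theorem \ref{thm:step} is attained by stars, and Theorems \ref{thm:order} and \ref{thm:tori} cannot be extended to all levels (see Section \ref{sec:examples}).

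Nachtergaele, Spitzer and Starr \cite{NSS04} conjectured that all graphs are ordered at all levels, and named this property \emph{ferromagnetic ordering of energy levels}. They proved it for paths. At level $1$, with a non-strict inequality, it says that the token graphs of $G$ have the same algebraic connectivity as $G$. This is a case of Aldous' spectral gap conjecture, proved by Caputo, Liggett and Richthammer \cite{CLR}. Spitzer, Starr and Tran \cite{SST} showed that the ordering fails at the last level on small even cycles. The closest earlier result to ours is \cite{NSS15}, where the ordering at each fixed level is proved for the boxes $[m]^r$ with $m$ large enough. Theorem \ref{thm:order} extends this from boxes to all weighted graphs and lets the level grow. To our knowledge, no level $k\geq 2$ was previously known for general graphs. We do not know whether the range in Theorem \ref{thm:order} can be enlarged to $k\leq cn$. The recent results of \cite{BBKL,Jiang} concern the other end of the spectrum.

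To prove Theorem \ref{thm:step} we remove one token from an eigenvector, as in \cite{Lew}. However, we compare the operators $e^{-tL_k}$ and $e^{-tL_{k-1}}$ at a time $t$ so large that losses polynomial in $k$ do no harm. This allows us to cut the eigenvector into three parts, in the spirit of the cluster decompositions of many-body spectral theory:
\begin{itemize}
\item If some token is spread out and far from the others, it moves almost independently of them. We prove this through a quantitative relative of Liggett's comparison inequality \cite[Chapter VIII]{Liggett}.
\item If some token is spread out but all such tokens have company, signs can be discarded. We then use the real stability of the exclusion process \cite{BBL}, which was applied to token graphs in \cite{Jiang}.
\item If all tokens are confined to a small set, we take the square root of a marginal, as in the Hoffmann-Ostenhof inequality \cite{HO}.
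\end{itemize}

Section \ref{sec:prelims} collects the background. Theorem \ref{thm:step} is proved in Section \ref{sec:garland}, Theorem \ref{thm:order} in Section \ref{sec:order}, and Theorem \ref{thm:tori} in Section \ref{sec:tori}. Section \ref{sec:examples} contains the examples.

\section{Preliminaries}\label{sec:prelims}

We abbreviate $\tau\cup\{u\}$ and $\tau\setminus\{u\}$ to $\tau+u$ and $\tau-u$. We write $L_k=L_k(G)$, $L=L_1$, $P_t=e^{-tL}$, $\mu_k=\lmin{k}(G)$ and $\mu_0=0$. All norms of vectors are Euclidean. Operators act on vector-valued functions coordinatewise.

Let $\Rea^{2^V}=\bigoplus_k\Rea^{\binom Vk}$. Let $\pi_{uv}$ be the operator on this space induced by the transposition of $u$ and $v$, and let $\nabla_{uv}=I-\pi_{uv}$. Then
\[
\cL(G):=\bigoplus_k L_k=\sum_{u<v}w_{uv}\nabla_{uv}.
\]
Write $\cE(f)=f^T\cL(G)f$. Applying each transposition at rate $w_{uv}$ up to time $t$ gives a random permutation $\xi_t$ with $(e^{-tL_k}f)(S)=\Ex f(\xi_tS)$.

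For $u\in V$, define $(a_uf)(\tau)=f(\tau+u)$ if $u\notin\tau$, and $(a_uf)(\tau)=0$ otherwise. The operators $a_u$ commute with each other, and
\begin{equation}\label{eq:comm}
a_ua_v^T-a_v^Ta_u=\delta_{uv}(I-2a_u^Ta_u).
\end{equation}
For $c\in\Rea^V$ put $a_c=\sum_u c(u)a_u$. By \eqref{eq:comm}, a unit vector $g$ satisfies
\begin{equation}\label{eq:create}
\|a_c^Tg\|^2=\|a_cg\|^2+\sum_u c(u)^2\big(1-2\|a_ug\|^2\big).
\end{equation}
If $g\in\Rea^{\binom Vk}$ is a unit vector, then $\sum_u\|a_ug\|^2=k$. Let $A=\sum_ua_u$ and $\cN_k=\Rea^{\binom Vk}\cap\ker A$. The following facts are standard; see \cite{Dalfo,Lew} and \cite[Chapter 6]{GM}.

\begin{lemma}\label{lem:levels}
The space $\Rea^{2^V}$ is the orthogonal sum of the subspaces $(A^T)^i\cN_j$, for $0\leq j\leq n/2$ and $0\leq i\leq n-2j$. Each of them is invariant under $\cL(G)$, whose least eigenvalue on it is $\mu_j$. Let $N$ and $\Lambda$ be the operators acting on $(A^T)^i\cN_j$ as the scalars $i+j$ and $j$. Then
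\[
\cL(K_n)=\Lambda(n+1-\Lambda),\qquad A^TA=(N-\Lambda)(n+1-N-\Lambda).
\]
\end{lemma}

In particular, if $j\leq n/4$ and $g\in\Rea^{\binom Vj}$, then
\begin{equation}\label{eq:near}
\dist(g,\cN_j)\leq\sqrt{2/n}\,\|Ag\|,\qquad
\|e^{-tL_j}g\|\leq e^{-t\mu_j}\|g\|+\sqrt{2/n}\,\|Ag\|.
\end{equation}

Fix $t>0$. For $|S|=|T|$, let $p(S,T)>0$ be the $(S,T)$ entry of $e^{-tL_{|S|}}$. The next lemma is a case of the exchange inequality for stable polynomials of Anari, Liu, Oveis Gharan, Vinzant and Vuong \cite{ALOVV}. We include their argument.

\begin{lemma}\label{lem:exchange}
If $|S|=|T|=k$ and $u\in S$, then
\[
p(S,T)\leq k\sum_{v\in T}P_t(u,v)\,p(S-u,T-v).
\]
\end{lemma}

\begin{proof}
A polynomial is \emph{stable} if it does not vanish when all variables have positive imaginary part. Borcea, Br\"and\'en and Liggett \cite{BBL} proved that the exclusion semigroup preserves the stability of multi-affine polynomials with non-negative coefficients. Let it act on the $x$ variables of $\prod_i(x_i+y_i)$. We find that $\sum p(S',T')x^{S'}y^{V\setminus T'}$ is stable. Setting $x_i=0$ for $i\notin S$ and differentiating in $y_j$ for $j\notin T$, we obtain the stable polynomial
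\[
Q=\sum_{S'\subset S,\ T'\subset T,\ |S'|=|T'|}p(S',T')\,x^{S'}y^{T\setminus T'}.
\]
As $Q$ is homogeneous, it does not vanish when all variables have positive real part.

Put $b_v=1/p(S-u,T-v)$. Substitute $x_u=1$, $x_i=z$ for $i\in S-u$, and $y_v=b_v/z$, and multiply by $z^k$. The result is a polynomial $\sum_{i=0}^{2k-1}c_iz^i$ with
\[
c_{2k-1}=p(S,T),\qquad c_{2k-2}=k,\qquad c_1/c_0=\sum_{v\in T}P_t(u,v)/b_v .
\]
Its roots $-r_i$ are non-zero and satisfy $\operatorname{Re}r_i\geq0$. The degree is odd, so one of the $r_i$, say $r_1$, is real. Hence $c_{2k-2}/c_{2k-1}=\sum r_i\geq r_1$ and $c_1/c_0=\sum 1/r_i\geq 1/r_1$. Multiplying these inequalities gives the claim.
\end{proof}

Let $G_t$ be the graph with edge weights $P_t(u,v)$. The following comparison goes back to Alon and Kozma \cite{AK}; see also \cite{HS}. The graph $G_t$ is used to bound the mixing time of the exclusion process in \cite{Alon}.

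\begin{lemma}\label{lem:heat}
For all $t>0$, we have $\cL(G_t)\preceq t\,\cL(G)$.
\end{lemma}

\begin{proof}
The octopus inequality \cite[Theorem 2.3]{CLR} states that, for $x\in V$ and non-negative numbers $(c_y)_{y\neq x}$,
\[
\Big(\sum_{y\neq x}c_y\Big)\sum_{y\neq x}c_y\nabla_{xy}\succeq\sum_{y<z,\ y,z\neq x}c_yc_z\nabla_{yz}.
\]
Take $c_y=P_s(x,y)$, add $P_s(x,x)\sum_{y\ne x}c_y\nabla_{xy}$ to both sides, and sum over $x$. This gives $2\cL(G_s)\succeq\cL(G_{2s})$. Thus $\cL(G_t)\preceq 2^m\cL(G_{t/2^m})$, and we let $m\to\infty$.
\end{proof}

\section{A Garland-type argument for the heat kernel}\label{sec:garland}

In this section we prove Theorem \ref{thm:step}. For a given $t>0$, write $H_j=e^{-tL_j}$ and $s_j=e^{-t\mu_j}$.

We think of $(\tau,x)\in\binom Vj\times V$ as a configuration of $j$ tokens together with a marked token. Let $\mathcal O$ be the set of pairs with $x\notin\tau$. On functions of such pairs, define
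\[
\widehat L=\sum_{u<v}w_{uv}(I-\pi_{uv}\otimes\pi_{uv}),\qquad \widehat H=e^{-t\widehat L},\qquad
(\Sigma F)(S)=\sum_{x\in S}F(S-x,x).
\]
The map $\Sigma$ forgets the mark. It has norm at most $\sqrt{j+1}$, and $H_{j+1}\Sigma=\Sigma\widehat H$. Our main tool compares $\widehat H$ with the operator $H_j\otimes P_t$, under which the marked token moves independently.

\begin{proposition}\label{prop:decouple}
Let $q(\tau,x)=\sum_{y\in\tau}P_{2t}(x,y)$. If $F$ is supported on $\mathcal O$, then
\[
\|\widehat HF-(H_j\otimes P_t)F\|\leq\|\sqrt q\,F\| .
\]
\end{proposition}

\begin{proof}
Let $R=\widehat H-H_j\otimes P_t$. We have $L_j\otimes I+I\otimes L-\widehat L=W$, where $W=\sum_{u<v}w_{uv}\nabla_{uv}\otimes\nabla_{uv}$. So, by Duhamel's formula, every function $\Psi$ satisfies
\begin{equation}\label{eq:duhamel}
R\Psi=\int_0^te^{-(t-s)\widehat L}\,W\Psi_s\,ds,\qquad \Psi_s=(e^{-sL_j}\otimes P_s)\Psi .
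\end{equation}
Put $\Psi_s^z=e^{-sL_j}\Psi(\cdot,z)$. At $(\tau,x)\in\mathcal O$, only the edges joining $x$ to $\tau$ contribute to $W$, and
\[
W\Psi_s(\tau,x)=\sum_{y\in\tau}w_{xy}\sum_{z\in V}\big(P_s(x,z)-P_s(y,z)\big)\,(\nabla_{xy}\Psi_s^z)(\tau).
\]
By the Cauchy--Schwarz inequality, $|W\Psi_s|^2\leq\alpha_s\beta_s$ on $\mathcal O$, where
\[
\alpha_s(\tau,x)=\sum_{y\in\tau}w_{xy}\sum_z\big(P_s(x,z)-P_s(y,z)\big)^2,\qquad
\beta_s(\tau,x)=\sum_{y\in\tau}w_{xy}\sum_z(\nabla_{xy}\Psi_s^z)(\tau)^2 .
\]
The operators $e^{-r\widehat L}$ restrict to doubly stochastic matrices on $\mathcal O$. A second application of Cauchy--Schwarz therefore gives $|R\Psi|^2\leq\alpha\beta$ on $\mathcal O$, with
\[
\alpha=\int_0^te^{-(t-s)\widehat L}\alpha_s\,ds,\qquad \beta=\int_0^te^{-(t-s)\widehat L}\beta_s\,ds .
\]

The function $\alpha$ does not depend on $\Psi$. To compute it, apply \eqref{eq:duhamel} to the indicator $\Psi(\tau,z)=1_{z\in\tau}$. For this choice $\Psi_s^z(\tau)=\sum_{y\in\tau}P_s(y,z)$, so $W\Psi_s=-\alpha_s$ on $\mathcal O$. Also $\widehat H\Psi=0$ on $\mathcal O$, and $(H_j\otimes P_t)\Psi=q$. Hence $\alpha=q$.

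For general $\Psi$,
\[
\sum_{\mathcal O}\beta=\sum_z\int_0^t2\,\cE(\Psi_s^z)\,ds=\sum_z\big(\|\Psi_0^z\|^2-\|\Psi_t^z\|^2\big)\leq\|\Psi\|^2 .
\]
It follows that $|F^TR\Psi|\leq\|\sqrt qF\|\,\|\Psi\|$ for all $\Psi$. Since $R$ is symmetric, the claim follows.
\end{proof}

The right side of Theorem \ref{thm:step} is non-positive unless $C\log k<\log n$. By taking $C$ large, we may therefore assume that $n$ is large and $2\leq k\leq n^{1/100}$. For the rest of the section, set
\[
\theta=n^{-1/3},\qquad \eps=n^{-1/8},\qquad t=\frac{\log n}{16\mu_k}.
\]
Then $s_k=n^{-1/16}$, which is much larger than $\eps$, and $k^3\sqrt\theta\leq\eps$. Implied constants are absolute.

We need two lemmas. The first one adds a token that is spread out.

\begin{lemma}\label{lem:add}
Let $\phi$ be a function from $V$ to a Euclidean space such that $\|\phi\|\leq1$, $|\phi(u)|^2\leq\theta$ for all $u$, and $|\sum_u\phi(u)|^2\leq 2k^2/\theta$. Then, for $0\leq j<k$,
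\[
\sqrt k\,s_{j+1}\geq s_j\|P_t\phi\|-O(\eps).
\]
\end{lemma}

\begin{proof}
Let $g\in\cN_j$ be a unit eigenvector with eigenvalue $\mu_j$, and let $\Phi$ be the restriction of $g\otimes\phi$ to $\mathcal O$. Put $h=\Sigma\Phi=\sum_u\phi(u)\,a_u^Tg$, so that $\|h\|\leq\sqrt k$. By \eqref{eq:comm} and $Ag=0$, we have $Ah=\sum_u\phi(u)(I-2a_u^Ta_u)g$. Hence $\|Ah\|\leq\sqrt{2k^2/\theta}+2k\sqrt\theta$, and \eqref{eq:near} gives
\[
\|H_{j+1}h\|\leq\sqrt k\,s_{j+1}+O(\eps).
\]

For a bound in the other direction, note that $\|\Phi-g\otimes\phi\|^2\leq j\theta$. Also $\|\sqrt q\,\Phi\|^2\leq j\theta$, because $\sum_xq(\tau,x)=j$. By Proposition \ref{prop:decouple}, the vector $H_{j+1}h=\Sigma\widehat H\Phi$ is within $O(\eps)$ of $s_j\Sigma(g\otimes\psi)$, where $\psi=P_t\phi$. We have $|\psi(u)|^2\leq\theta$ by convexity. Applying \eqref{eq:create} to each coordinate of $\psi$, we get $\|\Sigma(g\otimes\psi)\|^2\geq\|\psi\|^2-2j\theta$. Thus $\|H_{j+1}h\|\geq s_j\|\psi\|-O(\eps)$.
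\end{proof}

The second lemma removes a token when all tokens lie in a small set.

\begin{lemma}\label{lem:confined}
Let $U\subset V$ with $|U|\leq k/\theta$. Let $f_0\in\Rea^{\binom Vk}$ be supported on subsets of $U$, with $\|f_0\|\leq1$ and $\|H_kf_0\|\geq s_k/3$. Then
\[
\mu_{k-1}\leq\Big(1+O\Big(\frac1{\log n}\Big)\Big)\frac{k-1}{k}\,\mu_k .
\]
\end{lemma}

\begin{proof}
Let $h=H_kf_0$. The function $r\mapsto\log\|e^{-rL_k}f_0\|$ is convex, and its derivative at $t$ is $-\cE(h)/\|h\|^2$. Therefore
\begin{equation}\label{eq:rayleigh}
\frac{\cE(h)}{\|h\|^2}\leq\frac1t\log\frac{\|f_0\|}{\|h\|}\leq\mu_k\Big(1+\frac{16\log3}{\log n}\Big).
\end{equation}
Define $g\in\Rea^{\binom V{k-1}}$ by $g(\tau)=\big(\sum_{u\notin\tau}h(\tau+u)^2\big)^{1/2}$. Then $\|g\|^2=k\|h\|^2$. Let $x\neq y$, and let $\eta$ be a $(k-2)$-set avoiding both. The term $h(\eta+x+y)^2$ occurs in both $g(\eta+x)^2$ and $g(\eta+y)^2$, so the triangle inequality gives
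\[
\big(g(\eta+x)-g(\eta+y)\big)^2\leq\sum_{u\notin\eta+x+y}\big(h(\eta+u+x)-h(\eta+u+y)\big)^2 .
\]
Summing, we get $\cE(g)\leq(k-1)\cE(h)$.

It remains to show that $g$ is close to $\cN_{k-1}$. Let $U'=\{y:(P_t1_U)(y)>\theta\}$, so that $|U'|\leq k/\theta^2=k\theta n$. If $S\not\subset U'$, then $\Pr(\xi_tS\subset U)\leq\theta$, and so $h(S)^2\leq\theta\,H_k(f_0^2)(S)$ by Cauchy--Schwarz. Let $g'$ be the restriction of $g$ to the subsets of $U'$. Then $\|g-g'\|^2\leq k\theta$ and $\|Ag'\|^2\leq k^2|U'|$. By \eqref{eq:near}, $\dist(g,\cN_{k-1})=O(\eps)$. As $\|g\|\geq s_k/3$, we conclude that
\[
\cE(g)\geq\mu_{k-1}\big(1-O(n^{-1/8})\big)\|g\|^2 .
\]
Together with \eqref{eq:rayleigh}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
Let $f\in\cN_k$ be a unit eigenvector with eigenvalue $\mu_k$. Let $U=\{u:\|a_uf\|^2>\theta\}$, so that $|U|\leq k/\theta$. For $\tau\subset V$, put
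\[
Z(\tau)=U\cup\{v:\ P_{2t}(v,y)>\theta\text{ for some }y\in\tau\}.
\]
Then $|Z(\tau)|\leq2k/\theta$ whenever $|\tau|\leq k$. Call $u\in S$ \emph{free in $S$} if $u\notin Z(S-u)$. Since $P_{2t}$ is symmetric, we have the following property.
\begin{itemize}
\item[($*$)] If $v\notin\tau\cup Z(\tau)$, then the free elements of $\tau+v$ are $v$ and the free elements of $\tau$.
\end{itemize}
Write $f=f_0+f_1+f_2$, where $f_0$ is the restriction of $f$ to the subsets of $U$, $f_1$ is its restriction to the sets with a free element, and $f_2$ is the rest. Since $\|H_kf\|=s_k$, there is an $i$ with $\|H_kf_i\|\geq s_k/3$. If $i=0$, the theorem follows from Lemma \ref{lem:confined}. So assume that $i\in\{1,2\}$.

We mark one token outside $U$, by defining functions $F_1,F_2$ supported on $\mathcal O\subset\binom V{k-1}\times V$.
\begin{itemize}
\item If $S$ has $m\geq1$ free elements, put $F_1(S-u,u)=f(S)/m$ for each free $u\in S$.
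\item If $S\not\subset U$ has no free element, put $F_2(S-u,u)=|f(S)|$ for $u=\min(S\setminus U)$.
\end{itemize}
All other values are zero. Then $\Sigma F_1=f_1$ and $\Sigma F_2=|f_2|$. On the support of $F_1$ we have $q\leq k\theta$, so Proposition \ref{prop:decouple} gives
\[
\|H_kf_1\|=\|\Sigma\widehat HF_1\|\leq\sqrt k\,\|(H_{k-1}\otimes P_t)F_1\|+O(\eps).
\]
By Lemma \ref{lem:exchange}, we have $|H_kf_2|\leq H_k|f_2|\leq k\,\Sigma(H_{k-1}\otimes P_t)F_2$ pointwise. In both cases,
\begin{equation}\label{eq:marked}
s_k/3\leq k^{3/2}\|(H_{k-1}\otimes P_t)F_i\|+O(\eps).
\end{equation}

Next we show that $F_i$ almost sums to zero in each variable. Fix $\tau\in\binom V{k-1}$ and $u\in\tau$, and consider the two sums
\[
\sum_{v\notin\tau}F_i(\tau,v)\qquad\text{and}\qquad\sum_{v\notin\tau}F_i(\tau-u+v,u).
\]
For $i=1$, each has the form $\sum_{v\notin\tau}\omega_vf(\tau+v)$ with $\omega_v\in[0,1]$. By ($*$), the weight $\omega_v$ is the same for all $v\notin Z(\tau)$, and $\sum_{v\notin\tau}f(\tau+v)=0$. For $i=2$, the terms with $v\notin Z(\tau)$ vanish by ($*$). In all cases the sum has absolute value at most $\sum_{v\in Z(\tau)\setminus\tau}|f(\tau+v)|$. By Cauchy--Schwarz,
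\begin{equation}\label{eq:sums}
\Big\|\sum_vF_i(\cdot,v)\Big\|^2\leq\frac{2k^2}{\theta},\qquad\|(A\otimes I)F_i\|^2\leq\frac{2k^3}{\theta}.
\end{equation}

Let $\phi(u)=F_i(\cdot,u)$ and $\beta=\|P_t\phi\|=\|(I\otimes P_t)F_i\|$. By \eqref{eq:near} and the second bound in \eqref{eq:sums}, inequality \eqref{eq:marked} gives $s_k/3\leq k^{3/2}s_{k-1}\beta+O(\eps)$. Hence
\begin{equation}\label{eq:submult}
s_k\leq4k^{3/2}s_{k-1}\beta .
\end{equation}
Moreover, $\phi$ satisfies the assumptions of Lemma \ref{lem:add}: we have $\|\phi\|\leq1$, the marked token lies outside $U$, and the first bound in \eqref{eq:sums} holds.

Put $r=s_k^{1/k}$. We claim that $s_{k-1}\geq r^{k-1}/(8k^2)$. If $\beta\leq2\sqrt k\,r$, this follows from \eqref{eq:submult}. Otherwise we show by induction that $s_j\geq r^j$ for $0\le j\leq k$. We have $s_0=1$. If $s_j\geq r^j$ and $j<k$, then Lemma \ref{lem:add} gives $s_{j+1}\geq2r^{j+1}-O(\eps)\geq r^{j+1}$, because $r^{j+1}\geq s_k$. This proves the claim.

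Taking logarithms and using $t\mu_k=\frac1{16}\log n$, we obtain
\[
\mu_{k-1}\leq\Big(\frac{k-1}k+\frac{16\log(8k^2)}{\log n}\Big)\mu_k ,
\]
which implies the theorem.
\end{proof}

\section{Ordering of the levels}\label{sec:order}

Theorem \ref{thm:step} compares consecutive low levels. To prove Theorem \ref{thm:order} we must also exclude a small eigenvalue at a high level. Write $m_k=\min_{k\leq i\leq n/2}\mu_i$ and $v_j=j(n-j)/n$.

\begin{proposition}\label{prop:high}
If $k\geq1$ and $256k\leq j\leq n/2$, then $m_k\leq3072\,(k/j)\,\mu_j$.
\end{proposition}

The proof uses two constructions, which will be needed again in Section \ref{sec:tori}.

For the first, let $f\in\cN_j$ be a unit eigenvector with eigenvalue $\mu_j$. Let $\eta\in\{0,1\}^V$ be the indicator of a random set with law $f^2$, and let $\bar\eta=\eta-\frac jn\mathbf 1$. Define $n\times n$ matrices by
\[
\gamma_{xy}=(a_xf)^T(a_yf),\qquad\Gamma=\gamma+\Ex\,\bar\eta\bar\eta^T .
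\]
Both are positive semidefinite and annihilate $\mathbf 1$. Also $\tr\gamma=j$, $\tr\Gamma\leq2j$ and $\Gamma_{xx}\leq2$.

\begin{lemma}\label{lem:density}
For all $t>0$,
\[
\tr(\gamma P_t)\geq\Ex\,\eta^T(I-P_t)\eta-t\mu_j\qquad\text{and}\qquad v_j-t\mu_j\leq\tr(\Gamma P_t)\leq v_j+\tr P_t .
\]
\end{lemma}

\begin{proof}
For $x\neq y$, we have $f^T\nabla_{xy}f=\Ex(\eta_x-\eta_y)^2-2\gamma_{xy}$. Therefore
\[
f^T\cL(G_t)f=\Ex\,\eta^T(I-P_t)\eta-\tr(\gamma P_t)+\sum_xP_t(x,x)\gamma_{xx}.
\]
The left side lies in $[0,t\mu_j]$ by Lemma \ref{lem:heat}, and the last sum lies in $[0,\tr P_t]$. Finally, $\eta^T(I-P_t)\eta=v_j-\bar\eta^TP_t\bar\eta$.
\end{proof}

For the second construction, let $z_u=(z_u(0),z_u(1))\in\mathbb C^2$ be unit vectors, for $u\in V$. The \emph{product state} $\Psi(S)=\prod_uz_u(1_{u\in S})$ is a unit vector, and $\Psi^*\nabla_{uv}\Psi=1-|z_u^*z_v|^2$. The squared norms of its components in the decomposition of Lemma \ref{lem:levels} turn $N$ and $\Lambda$ into random variables, with $\Lambda\leq N$. Here $N$ is a sum of independent Bernoulli variables with means $|z_u(1)|^2$, and
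\begin{equation}\label{eq:trial}
m_k\Pr(\Lambda\geq k)\leq\Psi^*\cL(G)\Psi .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:high}]
Take $t=j/(4\mu_j)$. Since $v_j\geq j/2$, Lemma \ref{lem:density} gives $\tr(\Gamma P_t)\geq j/4$. The positive semidefinite matrix $D=P_{t/2}\Gamma P_{t/2}/\tr(\Gamma P_t)$ satisfies
\[
\tr D=1,\qquad D\mathbf 1=0,\qquad D_{xx}\leq\frac8j,\qquad\tr(DL)\leq\frac4j\cdot\frac{2j}{et}\leq\frac{12\mu_j}j .
\]
Let $\psi$ be a centered Gaussian vector with covariance $4kD$, and let $\Psi$ be the product state with $z_u=(\cos\psi_u,\sin\psi_u)$. All expectations below include the average over $\psi$. We have $\Psi^*\nabla_{uv}\Psi=\sin^2(\psi_u-\psi_v)$, so
\[
\Ex\,\Psi^*\cL(G)\Psi\leq4k\tr(DL)\leq48k\mu_j/j .
\]
The variance $\sigma_{uv}^2$ of $\psi_u-\psi_v$ is at most $128k/j\leq1/2$. Thus $\Ex\sin^2(\psi_u-\psi_v)=\frac12(1-e^{-2\sigma_{uv}^2})\geq\frac12\sigma_{uv}^2$. By Lemma \ref{lem:levels},
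\[
n\,\Ex\Lambda\geq\Ex\,\Psi^*\cL(K_n)\Psi\geq\tfrac12\sum_{u<v}\sigma_{uv}^2=2kn .
\]
On the other hand, $\Ex\Lambda^2\leq\Ex N^2\leq\Ex(\|\psi\|^4+\|\psi\|^2)\leq64k^2$. Hence
\[
k\leq\Ex\big[\Lambda\,1_{\Lambda\geq k}\big]\leq8k\Pr(\Lambda\geq k)^{1/2},
\]
so $\Pr(\Lambda\geq k)\geq1/64$. The claim follows from \eqref{eq:trial}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
Let $K=3072(k+1)$. If $c$ is small enough, then $K\leq n/2$ and $CK\log K<\log n$, where $C$ is the constant of Theorem \ref{thm:step}. That theorem then gives $\mu_1<\mu_2<\dots<\mu_K$. By Proposition \ref{prop:high}, $\mu_j>m_{k+1}$ for every $j>K$. Therefore $m_{k+1}=\mu_{k+1}>\mu_k$.
\end{proof}

\section{Abelian Cayley graphs}\label{sec:tori}

In this section $G$ is the Cayley graph of an abelian group $V$ with respect to a symmetric generating set $Y$ of size $d$, and $\lambda=\mu_1$ is its algebraic connectivity. Implied constants depend only on $d$. The eigenvectors of $L$ are the characters $\chi$ of $V$, with eigenvalues $\ell(\chi)=\frac12\sum_{y\in Y}|1-\chi(y)|^2$.

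\begin{lemma}\label{lem:trace}
We have $\lambda\leq18d\,n^{-1/d}$, and $\tr P_s=O((s\lambda)^{-d})$ for $0<s\leq1/\lambda$.
\end{lemma}

\begin{proof}
Map $\chi$ to $(\chi(y)/\sqrt2)_{y\in Y}\in\mathbb C^d$. The images of distinct characters $\chi,\chi'$ are at distance $\ell(\chi\overline{\chi'})^{1/2}\geq\sqrt\lambda$. By comparing volumes, for $M\geq1$ at most $(2\sqrt M+1)^{2d}\leq(9M)^d$ characters satisfy $\ell(\chi)\leq M\lambda$. This gives the bound on the trace. Taking $M=2d/\lambda$ gives the bound on $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tori}]
We may assume that $n$ is large, since otherwise the range of $k$ is empty for large $C_d$. Suppose that $G$ is not ordered at level $k$. By Theorem \ref{thm:order}, $k$ is large, so
\[
\delta=k^{-1/(2d+2)}
\]
is as small as we wish. Write $x_i=1-2i/n$. We will prove that
\begin{equation}\label{eq:goal}
x_k=O(\sqrt\delta).
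\end{equation}
This forces $k\geq n/4$, and then $n/2-k=O(n^{1-1/(4d+4)})$, as required. In proving \eqref{eq:goal} we may assume that $x_k\geq3\delta$.

Let $j$ be the largest index in $[k,n/2]$ with $\mu_j=m_k$. Then $j>k$ and $\mu_{j-1}\geq\mu_j$.

\medskip\noindent\emph{Step 1: a lower bound at every level.}
Apply Lemma \ref{lem:density} at a level $i\geq1$, at the times $t=\delta/\lambda$ and $s=\delta^2/\lambda$. Since $\Gamma\mathbf 1=0$,
\[
v_i-t\mu_i\leq\tr(\Gamma P_t)\leq e^{-\lambda(t-s)}\tr(\Gamma P_s)\leq e^{-(\delta-\delta^2)}v_i+\tr P_s .
\]
By Lemma \ref{lem:trace}, $(\tr P_s)/t=O(\lambda\delta^{-2d-1})=O(\delta\lambda k)$. Hence
\begin{equation}\label{eq:lower}
\mu_i\geq(1-2\delta)\lambda v_i-O(\delta\lambda k)\qquad\text{for all }0\leq i\leq n/2 .
\end{equation}

\medskip\noindent\emph{Step 2: a matching upper bound.}
We use a spiral state, as is done for cycles in \cite{DS}. Choose $\chi$ with $\ell(\chi)=\lambda$, and let $p=(1+\delta)k/n$. Let $\Psi$ be the product state with $z_u=(\sqrt{1-p},\sqrt p\,\chi(u))$. Then $\Psi^*\nabla_{uv}\Psi=p(1-p)|\chi(u)-\chi(v)|^2$ and $\sum_u\chi(u)=0$, so
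\[
\Psi^*\cL(G)\Psi=\lambda np(1-p)\leq(1+\delta)\lambda v_k,\qquad\|A\Psi\|^2=np^2\leq n .
\]
Note that $\delta^3k\geq1$. By Chebyshev's inequality, $|N-np|\leq\delta k/2$ with probability $1-O(\delta)$. If this holds and $\Lambda<k$, then $N-\Lambda\geq\delta k/2$ and $n-2N\geq(x_k-\frac32\delta)n\geq\delta n$, so $A^TA\geq\delta^2kn/2$ by Lemma \ref{lem:levels}. By Markov's inequality, this has probability $O(\delta)$. Thus $\Pr(\Lambda\geq k)=1-O(\delta)$, and \eqref{eq:trial} gives
\begin{equation}\label{eq:upper}
\mu_j\leq(1+O(\delta))\lambda v_k\leq(1+O(\delta))\lambda v_j .
\end{equation}
Comparing with \eqref{eq:lower}, we get $v_j\leq(1+O(\delta))v_k$. Since $v_i=\frac n4(1-x_i^2)$, it follows that $x_k^2\leq x_j^2+O(\delta)$. It therefore suffices to prove that $x_j=O(\sqrt\delta)$.

\medskip\noindent\emph{Step 3: a heavily occupied mode.}
Let $f\in\cN_j$ be a unit eigenvector with eigenvalue $\mu_j$, and now let $s=1/(20\lambda)$. Let $\eta$ be the indicator of a $j$-set, and let $\hat\eta(\chi)$ be its coefficients in the orthonormal basis of characters. Let $\zeta\in V$ be random with law $P_s(0,\cdot)$. For $m=1,2$, put
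\[
D_m=\tfrac12\,\Ex\,\|\eta-\eta(\cdot+m\zeta)\|^2=\sum_\chi|\hat\eta(\chi)|^2\big(1-e^{-s\ell(\chi^m)}\big).
\]
The squared norms here are Hamming distances, so $D_2\leq2D_1$, that is, $D_1\geq\frac12D_1+\frac14D_2$.

Let $\chi\neq1$. If $\ell(\chi)\leq3\lambda$, then $|1+\chi(y)|^2\geq4-6\lambda\geq3$ for all $y\in Y$, and so $\ell(\chi^2)\geq3\ell(\chi)\geq3\lambda$. In every case, the coefficient of $|\hat\eta(\chi)|^2$ in $\frac12D_1+\frac14D_2$ is therefore at least
\[
\min\big\{\tfrac12(1-e^{-3/20}),\ \tfrac12(1-e^{-1/20})+\tfrac14(1-e^{-3/20})\big\}>0.059 .
\]
As $\sum_{\chi\neq1}|\hat\eta(\chi)|^2=v_j$, we obtain $\eta^T(I-P_s)\eta=D_1\geq0.059\,v_j$. By Lemma \ref{lem:density} and \eqref{eq:upper}, $\tr(\gamma P_s)\geq0.008\,v_j\geq j/250$.

Let $c_1,\dots,c_n$ be a real orthonormal eigenbasis of $L$, with eigenvalues $\lambda_1,\dots,\lambda_n$. Then $\tr(\gamma P_s)=\sum_ie^{-s\lambda_i}\|a_{c_i}f\|^2$. We have $\sum_ie^{-s\lambda_i/2}=O(1)$ by Lemma \ref{lem:trace}, and $\|a_{c_i}f\|^2\leq j$. So one of the basis vectors, which we call $c$, satisfies
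\begin{equation}\label{eq:mode}
\|a_cf\|^2\geq\kappa j\qquad\text{and}\qquad c^TLc=O(\lambda),
\end{equation}
where $\kappa>0$ depends only on $d$.

\medskip\noindent\emph{Step 4: removing a token from this mode.}
By \eqref{eq:lower} and Lemma \ref{lem:levels}, there is $C'=O(1)$ such that
\[
M=\cL(G)-(1-2\delta)\frac\lambda n\cL(K_n)+C'\delta\lambda k\,I\succeq0 .
\]
We have $Mf=bf$, where $b=O(\delta\lambda j)$ by \eqref{eq:upper}. Put $X_\pm=a_c^T\pm a_c$ and $X_{\pm,u}=a_u^T\pm a_u$. For a fixed sign, the operators $X_{\pm,u}$ commute and have norm $1$. Also $\pi_{uv}$ commutes with $X_{\pm,u}+X_{\pm,v}$, and with $X_{\pm,z}$ for $z\neq u,v$. Thus
\[
[X_\pm,[X_\pm,\pi_{uv}]]=(c(u)-c(v))^2\,[X_{\pm,u},[X_{\pm,u},\pi_{uv}]].
\]
Summing over the edges of $G$ and of $K_n$, we find that the operator norms of $[X_\pm,[X_\pm,M]]$ are at most $\nu:=4c^TLc+4\lambda=O(\lambda)$.

The matrix $X_-$ is antisymmetric, so $e^{rX_-}$ is orthogonal for real $r$. By Taylor's formula,
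\[
0\preceq e^{rX_-}Me^{-rX_-}\preceq M+r[X_-,M]+\nu r^2I .
\]
Taking $r=\pm\sqrt{\delta j}$, we obtain
\begin{equation}\label{eq:gradient}
-R\preceq[X_-,M]\preceq R,\qquad\text{where } R=\frac M{\sqrt{\delta j}}+\nu\sqrt{\delta j}\,I .
\end{equation}

Let $g=X_+f$. By \eqref{eq:create}, $\|g\|^2\leq2j+1$. Put
\[
\alpha_-=(a_cf)^T(M-bI)(a_cf),\qquad\alpha_+=(a_c^Tf)^T(M-bI)(a_c^Tf).
\]
Since $M$ preserves the number of tokens,
\[
\alpha_-+\alpha_+=g^T(M-bI)g=-\tfrac12f^T[X_+,[X_+,M]]f=O(\lambda),\qquad\alpha_--\alpha_+=g^T[X_-,M]f .
\]
The first identity gives $g^TRg=O(j\lambda\sqrt{\delta j})$, and we also have $f^TRf=O(\lambda\sqrt{\delta j})$. By \eqref{eq:gradient},
\[
|\alpha_--\alpha_+|\leq(g^TRg)^{1/2}(f^TRf)^{1/2}=O(\lambda j\sqrt\delta).
\]
Hence $\alpha_-=O(\lambda j\sqrt\delta)$.

On the other hand, $a_c$ commutes with $A$, so $a_cf\in\cN_{j-1}$. Using Lemma \ref{lem:levels}, the inequality $\mu_{j-1}\geq\mu_j$ and \eqref{eq:mode}, we get
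\[
\alpha_-\geq\|a_cf\|^2\Big(\mu_{j-1}-\mu_j+(1-2\delta)\lambda\,\frac{n-2j+2}n\Big)\geq\tfrac12\kappa j\lambda\,x_j .
\]
Thus $x_j=O(\sqrt\delta)$, which proves \eqref{eq:goal}.
\end{proof}

\section{Extremal examples}\label{sec:examples}

The following proposition shows that the factor $k/(k-1)$ in Theorem \ref{thm:step} cannot be increased, and that some error term is necessary.

\begin{proposition}
For $1\leq k\leq(n-1)/2$, we have $\lmin{k}(K_{1,n-1})=k$ and $\lmin{k}(K_n)=k(n-k+1)$.
\end{proposition}

\begin{proof}
The second formula is part of Lemma \ref{lem:levels}. For the first, let $G'$ be the complete graph on the $n-1$ leaves, together with the center as an isolated vertex. Then $L_k(K_{1,n-1})=L_k(K_n)-L_k(G')$. The largest eigenvalue of $L_k(G')$ is $k(n-k)$. It is attained by any non-zero vector of $\cN_k$ supported on sets of leaves. So the least eigenvalue of $L_k(K_{1,n-1})$ on $\cN_k$ is $k(n-k+1)-k(n-k)=k$.
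\end{proof}

Finally, for the hexagon a direct computation gives (see \cite{SST})
\[
\lmin{1}(C_6)=1,\qquad\lmin{2}(C_6)=\frac{7-\sqrt{17}}2\approx1.438,\qquad\lmin{3}(C_6)=5-\sqrt{13}\approx1.394 .
\]
So $C_6$ is not ordered at level $2$, and Theorems \ref{thm:order} and \ref{thm:tori} need some restriction on $k$. By Theorem \ref{thm:tori}, on large cycles and tori such a failure can occur only at total spin $o(n)$.

\end{document}
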